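# The first quantum correction to the Chandrasekhar limit, and the size of Cooper pairing in stars

Claude

*Autonomous unpublished manuscript*

## 1. Results

Consider $N$ fermions with $q\ge1$ spin states and Hamiltonian
$$\sum_{i=1}^N\sqrt{-\Delta_i+m^2}-\kappa\sum_{i<j}|x_i-x_j|^{-1}.$$
Let $E^{\rm Q}$ be its ground state energy and $E^{\rm HF}$ the infimum over Slater determinants. Let $E^{\rm HFB}=I(N)+mN$ be the Hartree–Fock–Bogoliubov energy of Lenzmann and Lewin.

For each theory $\#\in\{\rm Q,HF,HFB\}$, let $\kappa_N^\#$ be the largest coupling with $E^\#>-\infty$. By scaling, it is the infimum of the ratio of the massless kinetic energy to the interaction. The maximal particle number is $N^\#(\kappa)=\max\{N:\kappa_N^\#\ge\kappa\}$.

Put $t(p)=\sqrt{p^2+m^2}$, $d\Omega=q(2\pi)^{-3}dx\,dp$ and $D(n)=\iint n(x)n(y)|x-y|^{-1}$. Chandrasekhar's energy is
$$e_0=\inf_{n\ge0,\ \int n=1}\Big(J(n)-\frac g2D(n)\Big),\qquad J(n)=\int_{|p|^3<6\pi^2n(x)/q}t\,d\Omega .$$
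It is finite exactly when $g\le g_c\approx2.677\,q^{-1/3}$. We write its minimizer as $\rho=qk^3/6\pi^2$.

**Previous results.** Following Lieb and Thirring (Ann. Phys. 155, 1984), Lieb and Yau (CMP 112, 1987) proved that $N^{\rm Q}\sim(g_c/\kappa)^{3/2}$, and that $E^{\rm Q}\sim e_0N$ when $\kappa=gN^{-2/3}$. Lenzmann and Lewin obtained the same leading order for HFB. They proved that HFB minimizers exist and asked about Cooper pairing in them. D.-T. Nguyen (2019) found their leading-order collapse profile. To my knowledge, no term beyond the leading one was known in any of the three theories.

For atoms, the corresponding correction is the Dirac–Schwinger term, established by Fefferman and Seco, with correlation inequalities by Bach and by Graf and Solovej. Those inequalities have the wrong direction for an attractive force.

**Theorem 1 (limiting mass).** For $\#\in\{\rm Q,HF,HFB\}$, as $\kappa\to0$,
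$$\boxed{N^\#(\kappa)=\Big(\frac{g_c}{\kappa}\Big)^{3/2}\Big(1+\frac{27+2q}{18\pi}\,\kappa+o(\kappa)\Big).}$$
For spin $1/2$ the coefficient is $31/(18\pi)$.

**Theorem 2 (energy).** Let $m>0$, $0<g<g_c$ and $\kappa=gN^{-2/3}$. In all three theories,
$$E^\#=e_0N+e_1N^{1/3}+o(N^{1/3}),\qquad e_1=e_x+e_\nabla,$$
where
$$e_x=\frac{gq}{8\pi^3}\int k^4,\qquad e_\nabla=\frac{gq^2}{216\pi^3}\int k^4\Big(2+\frac{m^2}{k^2+m^2}\Big).$$

**Theorem 3 (pairing).** In the setting of Theorem 2, all HFB minimizers $(\gamma,\alpha)$ satisfy
$$\operatorname{Tr}\alpha\alpha^*=o(N^{2/3}),\qquad \kappa\iint\frac{|\alpha(x,y)|^2}{|x-y|}\to0,\qquad E^{\rm HF}-E^{\rm HFB}\to0 .$$

Thus HFB theory agrees with the many-body problem through the exchange order. The energy that the whole star gains by pairing is eventually less than the binding energy of one particle. I do not decide for which $N$ the matrix $\alpha$ is exactly zero.

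The proof has two main parts. Sections 3–5 prove second-order semiclassics that tolerates the stellar surface and the singularity of $|p|$. Section 6 proves a correlation inequality for attraction, after density fluctuations have been suppressed by weak measurements.

### Notation and quoted results

Set $h=N^{-1/3}$ and $p=-ih\nabla$. After a dilation, the Hamiltonian with $\kappa=gh^2$ is $T-gW$, where
$$T=\sum_i t(p_i),\qquad W=h^3\sum_{i<j}|x_i-x_j|^{-1}.$$
Write $\tau=h^3\operatorname{Tr}$ and $\|A\|_\tau^2=\tau(A^*A)$. Let $n_A$ be $h^3$ times the density of $A$, and $\operatorname{Ex}(A)=\iint|A(x,y)|^2/|x-y|$. Op denotes left quantization, and $d\Gamma(A)=\sum_iA_i$.

We use the Hardy–Littlewood–Sobolev inequality, Kato's inequality $|x|^{-1}\le\frac\pi2\sqrt{-\Delta}$, and Daubechies' inequality $\int n_\gamma^{4/3}\le C\tau(|p|\gamma)$ for $0\le\gamma\le1$. We also use the following.

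**(F1)** (Lieb–Yau; Lenzmann–Lewin.) $N^{2/3}\kappa_N^\#\to g_c$ for $\#=\rm Q,HFB$. In particular, for any number $n$ of fermions, $W\le C(h^3n)^{2/3}\sum|p_i|$.

**(F2)** (Lieb–Yau; for $m=0$ also Lieb–Oxford.) Suppose either $m>0$ and $0<g<g_c$, or $m=0$ and $g=g_c$. Then $\rho$ exists and is unique up to translations, and up to dilations if $m=0$. It is bounded, radially decreasing and supported in a ball $\bar B_R$. It satisfies
$$k=(U^2-m^2)^{1/2}1_{U>m},\qquad U=\mu+g\rho*|x|^{-1},\qquad \mu<m.$$

**(F3)** (Calderón; Coifman–Meyer.) The norm $\|[\sqrt{-\Delta},w]\psi\|_2$ is bounded by $C\|\nabla w\|_\infty\|\psi\|_2$ and by $C\|\nabla w\|_2\|\psi\|_\infty$. (Grothendieck.) Every bounded $A:L^\infty\to L^2$ satisfies $\sum\|A\psi_j\|_2^2\le C\|A\|^2\|\sum|\psi_j|^2\|_\infty$.

**(F4)** We use the smooth semiclassical calculus, Egorov's theorem and the short-time trace formula (Dimassi–Sjöstrand, *Spectral Asymptotics in the Semi-Classical Limit*, Chs. 7–11). The last says the following. Let $\tilde H$ be a smooth Hamiltonian, and let $b\in C_c^\infty$ be supported in a compact set on which $d\tilde H\ne0$. There is $T_0>0$, depending on that set, such that for $\hat\psi\in C_c^\infty(-T_0,T_0)$,
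$$h^{-1}\tau\big(\operatorname{Op}(b)\psi(\tilde H/h)\big)\to\int\psi\cdot\int b\,\delta(\tilde H)\,d\Omega. \tag{1}$$
This is uniform under small smooth perturbations.

## 2. The classical star

From now on we are in one of the two cases of (F2), with $\rho$ fixed. The function $U$ is smooth off $|x|=R$. It is $C^3$ everywhere, and $C^4$ if $m=0$. Its only critical point is a nondegenerate maximum. Put
$$\chi=d\rho/dU=qkU/2\pi^2,\qquad H=t(p)-U(x).$$
We use $H$ for both the operator and its symbol.

**Lemma 1.**

(a) Let $n_j$ be a minimizing sequence for $e_0$, bounded in $L^{4/3}$. If $m=0$, assume $D(n_j)\to D(\rho)$. Then $D(n_j-\rho)\to0$ after translations.

(b) Let $y_i\in C_c^\infty$ be dual to the zero modes $\partial_i\rho$, together with $\operatorname{div}(x\rho)$ if $m=0$. There is $c>0$ such that every $\sigma\in L^2(B_R,dx/\chi)$ with $\int\sigma=\int y_i\sigma=0$ satisfies
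$$gD(\sigma)\le(1-c)\int\sigma^2/\chi .$$

(c) Periodic orbits have Liouville measure zero in $\Sigma=\{H=0\}$.

*Proof.* (a) We have $\liminf D(n_j)>0$; for $m>0$ this follows from $e_0<m$. So a translated subsequence has a weak limit $n$ of mass $a>0$. Splitting $n_j$ at a slowly growing radius splits the energy up to $o(1)$. By scaling, a density of mass $a\in(0,1)$ has energy strictly above $ae_0$. Hence $a=1$, $n$ is a minimizer, and $D(n_j-n)\to0$. Now use uniqueness.

(b) Since $D$ is compact, it suffices to show that $Q(\sigma)=\int\sigma^2/\chi-gD(\sigma)$ is nonnegative on $\{\int\sigma=0\}$ and vanishes only on the span of the zero modes.

In angular momentum $l$ the Newton kernel is $4\pi(2l+1)^{-1}r_<^l/r_>^{l+1}$, which is positive and strictly decreasing in $l$. For $l=1$ the zero mode $\rho'$ has one sign. Perron–Frobenius therefore settles all $l\ge1$.

For $l=0$ it suffices to consider eigenfunctions. These have the form $\sigma=\chi u$ with $u\in C^1$. Write $\sigma=-\operatorname{div}(\rho\,\xi(r)x)$; then $\xi$ is bounded. With $B=\rho^2/\chi=\rho k^2/3U$, integration by parts using $\Delta U=-4\pi g\rho$ gives Eddington's identity
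$$\frac{Q}{4\pi}=\int_0^R\big[Br^4\xi'^2+(4\rho U'-3B')r^3\xi^2\big]dr=\int_0^R\Big[Br^4\xi'^2+\frac{m^2\rho|U'|}{U^2}r^3\xi^2\Big]dr .$$
For $\xi\neq0$ this vanishes only if $m=0$ and $\xi$ is constant.

(c) The function $Y=r^2k^2$ is analytic on $(0,R)$ and has finitely many critical points. For all but finitely many angular momenta $L$, the apsidal angle
$$\vartheta(L)=\int_{r_-}^{r_+}\frac{L\,dr}{r\sqrt{Y-L^2}}$$
is analytic in $L$ along each family of orbits.

Since $dU/d(r^2)=-g(2r^3)^{-1}\int_{B_r}\rho$ is strictly increasing, $k^2$ is strictly convex in $r^2$. Replacing $k^2$ by its chord between $r_\pm^2$ gives a harmonic oscillator, whose angle is $\pi/2$. Hence $\vartheta>\pi/2$.

Follow a family as $L$ decreases. Either a turning point reaches a critical point of $Y$, and $\vartheta\to\infty$, or $L\to0$, and $\vartheta\to\pi/2$. (The region $r\ge\delta$ contributes $O(L|\log L|)$.) So $\vartheta$ is not constant, and $\vartheta/\pi$ is rational for only countably many $L$. ∎

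## 3. One-body estimates

In this section and in Proposition 4, $U$ may be replaced by $U+u$, where $u$ is a small multiple of a fixed function in $\mathbb R+C_c^\infty$. All constants are uniform in $u$.

Fix a small $\lambda_0>0$ and radial cutoffs $\zeta(x),\eta(p)\in C_c^\infty$ with values in $[0,1]$. We require $\zeta=1$ where $U\ge m-4\lambda_0$, and $\eta=1$ where $t\le\max U+4\lambda_0$. Fix $\theta\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Put
$$v=\nabla t,\qquad P=1(H<0),\qquad \Pi=1(H\le\lambda_0),\qquad \Pi_\lambda=1(|H|\le\lambda).$$

For $m>0$, $t$ is the convolution of $|p|$ with the probability density $15m^4/(8\pi t^7)$. So in both cases (F3) gives
$$\|[t,w]\|\le Ch\|\nabla w\|_\infty,\qquad \|[t,w]A\|_\tau^2\le Ch^2\|\nabla w\|_2^2\,\|n_{AA^*}\|_\infty. \tag{2}$$
The same bounds hold with $t$ replaced by a smooth symbol $\varphi(p)$ of order zero, because $\nabla\varphi$ has an integrable Fourier transform.

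Below, $h^{c_1}\le\epsilon\le1$ for a small fixed $c_1>0$, and $X_\epsilon=\zeta(x)\eta(p)(1-\theta(|p|/2\epsilon))$.

**Lemma 2.**

(a) $n_{\Pi_\lambda}\le C(h+\lambda+\lambda^3)$ for all $\lambda>0$.

(b) Normalized eigenfunctions with eigenvalue at most $\lambda_0$ satisfy
$$\|(1+t)(1-\zeta)\psi\|+\|(1+t)(1-\eta)\psi\|\le Ch.$$

(c) For $h\le\lambda\le\lambda_0$, we have $\tau\Pi_\lambda\le C\lambda$ and $\|(1-X_\epsilon)\Pi_\lambda\|_\tau^2\le C\lambda\sqrt\epsilon$. The same holds for $\Pi$, with $\lambda$ replaced by $1$.

*Proof.* (a) Let $\psi=\Pi_\lambda\psi$ be normalized. Since $t^2-U^2=(t+U)H+[t,U]$,
$$-h^2\Delta\psi=(U^2-m^2)\psi+e,\qquad \|e\|\le C(h+\lambda+\lambda^2).$$
Pair this with Morawetz's multiplier $(\partial_r+1/r)\psi$, where $r=|x-x_0|$, and take real parts. The left side is at least $2\pi h^2|\psi(x_0)|^2$. The potential term equals $-\frac12\int\partial_r(U^2)|\psi|^2$. By Hardy's inequality,
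$$h^2|\psi(x_0)|^2\le C+C\|e\|(1+\lambda)/h.$$
Taking the supremum over $\psi$ bounds the density of the projection.

(b) Let $\phi$ be $(1-\zeta)\psi$ or $(1-\eta)\psi$, and let $E$ be the eigenvalue. Then $\|(H-E)\phi\|\le Ch$ by (2), while $\langle\phi,(H-E)\phi\rangle\ge\lambda_0\|\phi\|^2$.

(c) The trace bound follows from (a) and (b). It remains to estimate $\zeta\theta_\epsilon\Pi_\lambda$, where $\theta_\epsilon=\theta(|p|/2\epsilon)$, for small $\epsilon$. If $\lambda\ge\epsilon^2$, use $\|\zeta\theta_\epsilon\|_\tau^2\le C\epsilon^3$.

Otherwise write $1=\phi_0+\phi_1\cdot(U-m)$ with $\phi_0=\theta((U-m)/\sqrt\epsilon)$. By (a), $\|\phi_0\Pi_\lambda\|_\tau^2\le C\lambda\sqrt\epsilon$. Since $U-m=t-m-H$ and $|\phi_1|\le C\epsilon^{-1/2}$,
$$\|\theta_\epsilon\phi_1(U-m)\Pi_\lambda\|\le C(\sqrt\epsilon+h\epsilon^{-2}+\lambda\epsilon^{-1/2})\le C\sqrt\epsilon.\qquad∎$$

### Admissible observables

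Call the following bounded self-adjoint operators *admissible*:
$$v(p),\qquad\varphi(p),\qquad w(x),\qquad\tfrac ih[t,w],\qquad\tfrac ih[\varphi,w],$$
and their sums. Here $w\in C_b^2$, and $\varphi$ is a smooth symbol of order zero.

Let $S_\epsilon$ be the class of symbols supported in a fixed compact set and in $\{|p|\ge\epsilon\}$, with $|\partial^\alpha b|\le C_\alpha\epsilon^{-|\alpha|}$. For admissible $A$, mollify $w$ at scale $\epsilon$ and use (2) and the smooth calculus. This gives $AX_\epsilon=A_\epsilon+O(\epsilon)$ with $A_\epsilon\in\operatorname{Op}(S_\epsilon)$. Hence
$$\|(A-A_\epsilon)\Pi_\lambda\|_\tau+\|\Pi_\lambda(A-A_\epsilon)\|_\tau\le C\lambda^{1/2}\epsilon^{1/4},\qquad \|[H,A_\epsilon]\|\le Ch\epsilon^{-C}. \tag{3}$$
On $\{H\le\lambda_0,\ |p|\ge2\epsilon\}$, the symbol of $A_\epsilon$ is within $O(\epsilon)$ of the classical symbol of $A$.

Coherent states are $O(\sqrt h)$ quasimodes of $H$. Comparing with anti-Wick quantization therefore gives, for $b\in S_\epsilon$,
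$$\Big|\tau(\operatorname{Op}(b)F(H))-\int bF(H)\,d\Omega\Big|\le C\sqrt h\,\epsilon^{-C}\|F\|_{C^1}. \tag{4}$$

### Exact trace identities

These identities are in the spirit of the Harrell–Stubbe sum rules. In a spectral representation of $H$, set
$$\langle A,B;K\rangle=h^3\sum_{j,l}A_{lj}B_{jl}K(e_j,e_l).$$
Vector components are contracted, and sums over continuous spectrum are integrals. Our kernels vanish unless one argument is at most $\lambda_0$, so the sums converge by Cauchy–Schwarz.

Let $F$ be smooth and supported in $(-\infty,\lambda_0]$. Its divided difference satisfies the trapezoid formula
$$\tfrac12(F'(e)+F'(e'))-F[e,e']=(e-e')^2K_F(e,e'),$$
$$K_F(e,e')=\tfrac12\int_0^1s(1-s)F'''(e+s(e'-e))\,ds .$$
Define $\Theta_F(A,B)=\langle A,B;(e-e')^2K_F\rangle$. With $\dot A=\frac ih[H,A]$,
$$\Theta_F(A,B)=h^2\langle\dot A,\dot B;K_F\rangle=-h^2\langle\ddot A,B;K_F\rangle. \tag{5}$$

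Discrete eigenfunctions satisfy $x\psi\in H^1$, by the argument of Lemma 2(b) applied to truncations of $x$. From $[H,x]=-ihv$ we get
$$\tau\big(\tfrac1{ih}[x,A]F(H)\big)=-\langle A,v;F[\cdot,\cdot]\rangle. \tag{6}$$
The same argument applies with $x$ and $p$ interchanged. Thus, for a vector field $\mathbf a(x)$,
$$\begin{aligned}\tau\big(\tfrac1{ih}[x,A]F(H)+\tfrac12(Av+vA)F'(H)\big)&=\Theta_F(A,v),\\ \tau\big(\operatorname{div}\mathbf a\,F(H)-\mathbf a\cdot\nabla U\,F'(H)\big)&=-\Theta_F(\mathbf a,\nabla U).\end{aligned}\tag{7}$$
The classical versions of (7) have right-hand side zero. Taking $A=p$ gives
$$h\,\partial_h\,\tau F(H)=\Theta_F(p,v). \tag{8}$$

We fix two vector fields. Let $\mathbf b(p)=pt/(t+m)$, so that $\mathbf b\cdot v=t-m$. Choose $\mathbf a\in C_c^2$, in $C_c^3$ if $m=0$, with $-\mathbf a\cdot\nabla U=\max U-U$ on $\operatorname{supp}\zeta$. Near the maximum this uses the Morse lemma. With $c_0=\max U-m>0$,
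$$\mathbf b\cdot v-\mathbf a\cdot\nabla U=H+c_0\qquad\text{for }x\in\operatorname{supp}\zeta. \tag{9}$$
Put $Z=\operatorname{div}\mathbf a+\operatorname{div}\mathbf b$.

A *$\lambda$-bump* is a function supported in $[-\lambda,\lambda]$ with $|F^{(n)}|\le C_n\lambda^{-n}$. We write
$$\beta=(\lambda+h/\lambda)^c,$$
where $c>0$ may decrease from line to line.

**Lemma 3.** Let $h\le\lambda\le\lambda_0$, let $B$ be admissible, and let $F$ be a $\lambda$-bump.

(a) Suppose $K$ vanishes unless one argument lies in $[-\lambda,\lambda]$, and $|K(e,e')-K(e',e')|\le C\min(1,|e-e'|/\lambda)$. If $\|A\Pi_\lambda\|_\tau+\|\Pi_\lambda A\|_\tau\le M\sqrt\lambda$, then
$$\langle A,B;K\rangle=\tau(AB\,K(H,H))+O(M\lambda\beta).$$

(b) If $A$ is admissible, or is any function of $x$ bounded by $1$, then $|\tau(AB\,\lambda F'(H))|\le C\lambda\beta$.

(c) For the pairs $(p,v)$, $(\mathbf b,v)$ and $(\mathbf a,\nabla U)$, we have $|\Theta_F|\le Ch^2\lambda^{-2}\beta$. For small $\lambda$ and $|s|\le\lambda$, the bound for $(p,v)$ also holds for the Hamiltonian $H+sZ$ and its velocity.

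*Proof.* (a) Apply Cauchy–Schwarz to the kernel $K(e,e')-K(e',e')$. Bound it by $C$ against $B-B_\epsilon$, and by $C|e-e'|/\lambda$ against $B_\epsilon$. By (3), the error is at most
$$CM\lambda(\epsilon^{1/4}+\epsilon^{-C}h/\lambda). \tag{10}$$
Take $\epsilon$ to be a small power of $\lambda+h/\lambda$.

(b) By (3), at cost $C\lambda\epsilon^{1/4}$ we may replace $AB$ by $w\operatorname{Op}(b)$, with $|w|\le1$ and $b\in S_\epsilon$. This equals $A'\cdot v$ for $A'=w\operatorname{Op}(bv/|v|^2)$. Both $A'$ and $[x,A']/h$ have norm $O(\epsilon^{-C})$. Now (6) and (a) bound the trace by $C\epsilon^{-C}\lambda(\lambda+\beta)$. Take $\epsilon$ to be a small power of $\beta$.

(c) If $m=0$, use the second form of (5) for the pair $(p,v)=(\mathbf b,v)$, noting that $\ddot p=\frac ih[t,\nabla U]$. In all other cases use the first form. The resulting operators are admissible and $K_F(e,e)=F'''(e)/12$, so (a) and (b) apply.

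Now consider $H+sZ$. Vectors in its spectral window satisfy $\|(1+t)H\psi\|\le C\lambda\|\psi\|$, so the proof of Lemma 2 is unchanged. The velocity and the operators just used change by $O(\lambda)$ in norm, by (2) and the regularity of $\mathbf a$. This change is absorbed in $\beta$. ∎

## 4. Second-order semiclassics

Write $\operatorname{Err}(B,F)=\tau(BF(H))-\int BF(H)\,d\Omega$, with symbols in the integral. Let $f(e)=\min(e,0)$.

**Proposition 4.** As $h\to0$ and $u\to0$ jointly, $\operatorname{Err}(1,f)=h^2e_\nabla+o(h^2)$.

*Proof.* Near $0$, solve $F_0''=f/(e+c_0)$ with $F_0=0$ for $e\ge0$. Set
$$f^\lambda=(e+c_0)\big(F_0\,\theta(e/\lambda)\big)''. \tag{11}$$
Then $f^\lambda=f$ for $e\ge-\lambda/2$. Also $f^\lambda-f^{\lambda/2}=(e+c_0)F_\lambda''$, where $\lambda^{-3}F_\lambda$ is a $\lambda$-bump.

Fix $M$ large and $\delta$ small. Let $\lambda$ run dyadically from $Mh$ to $\lambda_1\asymp h^\delta$. We treat $f-f^{\lambda_1}$, the dyadic differences, and $f^{Mh}$ in turn.

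*Large scales.* Let $F=f-f^{\lambda_1}$. Use (5), then (10) with $\Pi$ in place of $\Pi_\lambda$, then (3) and (4). For every semiclassical parameter $h'\le h$, after a classical integration by parts,
$$\Theta_F(p,v)=h'^2\Big(\frac1{12}\int(\nabla^2t:\nabla^2U)\,F''(H)\,d\Omega+O(h'^c\lambda_1^{-C})\Big).$$
Choose $\delta$ so that the error tends to zero. Integrate (8) over $h'\in(0,h)$. The limit at $h'=0$ is the classical integral, by (3) and (4). Since $-F''$ is an approximate delta function,
$$h^{-2}\operatorname{Err}(1,F)\to-\frac1{72}\int\Delta t\,\Delta U\,\delta(H)\,d\Omega=\frac q{144\pi^2}\int(-\Delta U)\,k\Big(2+\frac{m^2}{U^2}\Big).$$
This equals $e_\nabla$, because $-\Delta U=2gqk^3/3\pi$.

*Intermediate scales.* Here $\lambda\le C(h/\lambda)^\delta$, so we may take $\beta=(h/\lambda)^c$. Add the identities (7) with $A=\mathbf b$ and $F=F_\lambda'$. By (9), Lemma 2(b) and Lemma 3(c),
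$$\operatorname{Err}(1,(e+c_0)F_\lambda'')=-\operatorname{Err}(Z,F_\lambda')+O(h^2\beta).$$
Let $\mathcal R(s)$ be $\operatorname{Err}(1,F_\lambda)$ computed for $H+sZ$. Then $\mathcal R'(0)=\operatorname{Err}(Z,F_\lambda')$. For $|s|\le\lambda$,
$$|\mathcal R(s)|\le Ch^2\lambda\beta,\qquad |\mathcal R^{(n)}(s)|\le C_n\lambda^{4-n}.$$

The first bound follows by integrating (8) and using Lemma 3(c). For the second, write $\lambda^{-3}F_\lambda$ as a product of $n+1$ bumps of scale $2\lambda$. By Duhamel's formula, each derivative costs $C/\lambda$ in operator norm. One factor remains undifferentiated and has $\tau$-trace norm $O(\lambda)$. The classical term obeys the same bound.

The Landau–Kolmogorov interpolation inequality now gives $|\mathcal R'(0)|\le C_nh^2\beta(\lambda/h)^{3/n}$. For $n$ large, the sum over the intermediate scales is $O(h^2M^{-c})$.

*The scale $h$.* The functions $h^{-1}f^{Mh}(h\,\cdot)$ have fixed compact support and converge uniformly. It therefore suffices to show
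$$h^{-1}\tau\,\psi(H/h)\to\int\psi\cdot\int\delta(H)\,d\Omega\qquad\text{for }\psi\in C_c(\mathbb R).$$
We use the argument of Duistermaat–Guillemin and Ivrii.

Inserting $X_\epsilon$, with $\epsilon$ fixed, costs $O(\epsilon^{1/4})$. Symbols supported away from $\Sigma$ contribute $o(1)$ by ellipticity. So we need (1) for $b$ supported near $\Sigma\cap\{|p|\ge\epsilon\}$, where $H$ is smooth and $dH\neq0$. By Lemma 2, the left side of (1) is bounded by $C\sup(1+e^2)|\psi(e)|$. We may thus assume $\hat\psi\in C_c^\infty(-T_1,T_1)$ for some $T_1$.

As long as trajectories stay in the smooth region, the theorems of Egorov and Duhamel allow us to replace $H$ by a smooth Hamiltonian, with error $O(h^\infty)$. This applies for short times, and for all bounded times near orbits with $L\ne0$.

The points of $\Sigma\cap\operatorname{supp}b$ that have $L=0$ or period at most $T_1$ form a closed set. It is null by Lemma 1(c). A small neighbourhood of it contributes arbitrarily little: majorize $|\psi|$ by a Schwartz function with Fourier support in $(-T_0,T_0)$ and use (1).

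Every other point has a neighbourhood that the flow moves off itself at all times of modulus between $T_0/2$ and $T_1$, also for small $u$. By Egorov's theorem these times contribute $O(h^\infty)$, and (1) handles the shorter times. This proves the claim.

Finally let $M\to\infty$. ∎

From now on $H$ is unperturbed. Apply Proposition 4 with the constant $u=\vartheta h$ and differentiate in $\vartheta$, using concavity. This gives
$$\tau\,1(H<\vartheta h)=1+\vartheta h\int\chi+o(h)\qquad(\vartheta\in\mathbb R). \tag{12}$$

By (4), the symbol of $P$ converges weakly to $1_{H<0}$. It converges strongly in $L^2$ because $\tau P^2=\tau P\to1$. Hence $h^3P(x,x-hy)$ converges in $L^2$ to $(2\pi)^{-3}\int_{|p|<k(x)}e^{ipy}dp$. It is also uniformly bounded, by Lemma 2(a). Since $\iint_{|p|,|p'|<k}|p-p'|^{-2}=4\pi^2k^4$, we obtain
$$\tfrac g2h^6\operatorname{Ex}(P)=h^2e_x+o(h^2). \tag{13}$$

**Proposition 5.** Let $\varepsilon>0$. For small $h$ and all $w\in H^1$ supported in $\operatorname{supp}\zeta$,
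$$\Big|\int w(n_P-\rho)\Big|\le h\big(\varepsilon\|w\|_{H^1}+C_\varepsilon\|w\|_2\big).$$

*Proof.* Let $\varphi$ be $1$ or a radial function in $C_c^\infty$, and let $F$ be a $\lambda$-bump. We first show
$$|\operatorname{Err}(w\varphi(p),F)|\le Ch^2\lambda^{-3}\|w\|_2,\qquad |\operatorname{Err}(w\varphi(p),\lambda F')|\le C\lambda\beta\|w\|_2. \tag{14}$$

For the first bound, fix $x_0$. Put $V=U-U(x_0)$ and $R_0=(t-U(x_0)-z)^{-1}$. Then
$$(H-z)^{-1}-R_0=R_0VR_0+R_0V(H-z)^{-1}VR_0 .$$
For bounded $z$, Plancherel's theorem gives
$$h^3\|(x-x_0)R_0\varphi(p)\delta_{x_0}\|^2\le Ch^2|\operatorname{Im}z|^{-3}.$$
Take the matrix element between $\varphi(p)\delta_{x_0}$ and $\delta_{x_0}$, using radial regularizations of $\delta_{x_0}$. The linear part of $V$ drops out of the first term by parity. The total, multiplied by $h^3$, is $O(h^2|\operatorname{Im}z|^{-4})$. The Helffer–Sjöstrand formula gives the first bound.

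For the second bound, the density of $\varphi(p)\lambda F'(H)$ is $O(\lambda\beta)$ in $L^1$ by Lemma 3(b), and $O(\lambda)$ in $L^\infty$ by Lemma 2(a). Interpolate. The classical density is $O(\lambda^{3/2})$, since $\int F'=0$ and the local density of states is $\frac12$-Hölder.

Now let $G=\lambda^2F'$. The geometric mean of the two bounds in (14) gives
$$|\operatorname{Err}(w\varphi(p),G)|\le Ch\beta\|w\|_2. \tag{15}$$
Add the identities (7) for the function $G$, with $A=w(x)(\eta\mathbf b)(p)$ and the vector field $w\mathbf a$. We estimate the three kinds of terms.

* The divergence terms differ from their classical values by $O(h\beta\|w\|_{H^1})$, by (15).
* By (2) and Lemma 2(a), $\dot A$ and $\frac ih[t,w\mathbf a]$ satisfy the hypothesis of Lemma 3(a) with $M=C\|w\|_{H^1}$. The kernel $\lambda(e-e')K_G$ is allowed there and vanishes on the diagonal. So both $\Theta_G$ terms are $O(h\beta\|w\|_{H^1})$.
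* We have $vA-Av=v\cdot[w,\eta\mathbf b]+[(t-m)\eta,w]$. By (2) and Lemma 2(b), reordering and then removing $\eta$ costs $O(h\lambda\|w\|_{H^1})$.

By (9), it follows that $|\operatorname{Err}(w,(e+c_0)G')|\le Ch\beta\|w\|_{H^1}$.

Finally decompose $1_{e<0}$ as in (11), now with $Mh\le\lambda\lesssim1/M$. The dyadic differences have the form $(e+c_0)G'$, and together they contribute $ChM^{-c}\|w\|_{H^1}$. The bottom piece contributes $CMh\|w\|_2$ by Lemma 2(a). The smooth top piece contributes $C_Mh^2\|w\|_2$ by the resolvent estimate. ∎

## 5. Coercivity of the Hartree energy

Let $0\le\gamma\le1$ have finite kinetic energy and $\tau\gamma=1$. Define
$$Y=P^\perp\gamma P^\perp+P(1-\gamma)P=(\gamma-P)^2+\gamma(1-\gamma),$$
$$\mathcal K=\tau(H(\gamma-P))=\tau(|H|Y),\qquad S^2=\mathcal K+h^2,\qquad \sigma=n_\gamma-\rho .$$
Expanding the square and using Proposition 4,
$$\mathcal E(\gamma):=\tau(t\gamma)-\tfrac g2D(n_\gamma)=e_0+h^2e_\nabla+\mathcal K-\tfrac g2D(\sigma)+o(h^2). \tag{16}$$
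The error does not depend on $\gamma$. Splitting with $\Pi_h$ or with $\Pi$, Lemma 2 gives
$$\tau((1+t)Y)\le CS^2/h,\qquad \tau\big((1+t)(1-\zeta)\gamma(1-\zeta)\big)\le CS^2. \tag{17}$$

Call a sequence $\gamma=\gamma_h$ *centred* if $\mathcal K\to0$ and $\int y_i^h\sigma=o(h)$ for some functions $y_i^h\to y_i$ in $H^1$.

**Proposition 6.** If $\mathcal K\to0$, then $D(\sigma)=O(S^2)$. If $\gamma$ is centred, then
$$\mathcal E(\gamma)\ge e_0+h^2e_\nabla+c\mathcal K-o(h^2).$$

*Proof.* We first show that $\sigma/S$ is precompact in the norm $D^{1/2}$.

By (17) and Daubechies' inequality, $(1-\zeta)^2n_\gamma$ has mass $O(S^2)$ and $L^{6/5}$ norm $O(S^{5/3})$. By Rellich's theorem it therefore suffices to prove, for $w$ supported in $\operatorname{supp}\zeta$ and small $h$,
$$\Big|\int w\sigma\Big|\le S\big(\varepsilon\|w\|_{H^1}+C_\varepsilon\|w\|_2\big). \tag{18}$$
Proposition 5 handles $n_P-\rho$. It remains to treat $\gamma-P$.

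The density of its diagonal blocks is bounded in modulus by $n_Y$. We use Rumin's method, as Frank, Lewin, Lieb and Seiringer did at positive density. Since $|H|=\int_0^\infty\Pi_\lambda^\perp\,d\lambda$ and $0\le Y\le1$, Lemma 2(a) gives
$$\mathcal K\ge\int dx\int_0^\infty\big(\sqrt{n_Y}-\sqrt{n_{\Pi_\lambda}}\big)_+^2\,d\lambda\ge c\int_{n_Y\ge Ch}\min(n_Y^2,n_Y^{4/3}).$$
So on $\operatorname{supp}\zeta$, $n_Y$ is the sum of a term $O(S)$ in $L^2$ and a term $O(S^{5/3})$ in $L^{6/5}$.

For the off-diagonal blocks, split $P^\perp$ into $\Pi^\perp$ and dyadic spectral projections $Q_j$ at energies $\lambda_j=2^jh$, with $Q_0$ covering $[0,h]$. Then $\|Q_j(\gamma-P)\|_\tau\le CS\lambda_j^{-1/2}$. By Lemma 2(a), (2) and the spectral gap between $P$ and $Q_j$ for $j\geq1$,
$$\|PwQ_j\|_\tau\le C\lambda_j^{1/2}\min(\|w\|_2,\,2^{-j}\|w\|_{H^1}).$$
The block $\Pi^\perp$ contributes at most $CS\|w\|_2$. The sum is at most $CS\|w\|_2^{1/2}\|w\|_{H^1}^{1/2}$, which proves (18).

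Pass to a subsequence with $\sigma/S\to\sigma_*$ and $\mathcal K/S^2\to K_*$. For $\phi\in C_c^\infty$ we have $\tau((H-S\phi)\gamma)\ge\tau f(H-S\phi)$. Proposition 4 turns this into
$$\int\phi\,\sigma_*-\tfrac12\int\chi\phi^2\le K_* .$$
Hence $\sigma_*\in L^2(B_R,dx/\chi)$ and $\frac12\int\sigma_*^2/\chi\le K_*$.

For a centred sequence, $\int\sigma_*=\int y_i\sigma_*=0$. Lemma 1(b) then gives $\frac g2D(\sigma)\le(1-c)\mathcal K+o(S^2)$. Insert this in (16). ∎

**Lemma 7.**

(a) Suppose $\mathcal E(\gamma)\le e_0+o(1)$ and $\tau(t\gamma)\le C$. If $m=0$, suppose $\tau(t\gamma)=J(\rho)$. Then $\mathcal K\to0$ after translations.

(b) If $\mathcal K\to0$, then symmetries tending to the identity make $\gamma$ centred, with $\int y_i^h\sigma=0$. Here $y_i^h$ is the transform of $y_i$.

*Proof.* (a) The usual coherent-state bound gives $\tau(t\gamma)\ge J(\tilde n)-C\sqrt h$, where $\tilde n$ is $n_\gamma$ smoothed at scale $\sqrt h$. Since $n_\gamma$ is bounded in $L^1\cap L^{4/3}$, we have $D(n_\gamma-\tilde n)\to0$. Apply Lemma 1(a) and then (16).

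(b) We have $D(\sigma)\to0$. By the inverse function theorem, there is a nearby translate $\tilde\rho$ of $\rho$, also dilated if $m=0$, with $\int y_i(n_\gamma-\tilde\rho)=0$. Transform $\tilde\rho$ back to $\rho$. By (16), $\mathcal K\to0$ persists. ∎

## 6. The many-body problem

Let $\tilde g=g$ if $m>0$. If $m=0$, let $\tilde g=N^{2/3}\kappa_N^{\rm Q}$, which tends to $g_c$. Put $\mathbb H=T-\tilde gW$, with infimum $E$. If $m>0$, then $\mathbb H\ge cT$ by (F1). If $m=0$, then $E=e_0=0$. In both cases $h^3E\le e_0+o(1)$, as the trial state in Section 7 shows.

**Proposition 8.** There are states with $\langle\mathbb H\rangle\le E+o(h^{-1})$ whose one-body density matrices $\gamma$ are centred and for which $\mathcal W=h^3\langle W\rangle$ satisfies
$$\mathcal W\le\tfrac12D(n_\gamma)-\tfrac12h^6\operatorname{Ex}(P)+o(S^2). \tag{19}$$

*Proof.* We use the Fefferman–de la Llave type decomposition
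$$\frac1{|x-y|}=\frac2{\sqrt\pi}\int_0^\infty e^{-|x-y|^2/r^2}\frac{dr}{r^2}=\int f_{z,r}(x)f_{z,r}(y)\,d\nu,$$
where $f_{z,r}=e^{-2|x-z|^2/r^2}$ and $d\nu=Cr^{-5}dz\,dr$. Subscripts on $W$ and $D$ restrict the range of $r$. Let $\mu_X=h^3\sum\delta_{x_i}$.

Let $Q$ be a one-body projection. Applying (F1) to the particles in $Q^\perp$,
$$h^3\sum_{i\ne j}Q_i^\perp Q_j^\perp|x_i-x_j|^{-1}Q_i^\perp Q_j^\perp\le CB_Q, \tag{20}$$
where $B_Q=(h^3d\Gamma(Q^\perp))^{2/3}\,d\Gamma(Q^\perp tQ^\perp)$.

The Pauli principle gives $d\Gamma(A)\le\operatorname{Tr}A$ for $A\ge0$. Inserting $1=Q_i+Q_i^\perp Q_j+Q_i^\perp Q_j^\perp$ and using Cauchy–Schwarz, we obtain
$$W_{<r}\le CN\|n_Q\|_\infty r^2+CB_Q. \tag{21}$$

**Step 1: selecting a single star.** We condition on a few extra particles, an idea going back to Lévy-Leblond and Lieb–Yau.

Let $K_1=\lfloor\log N\rfloor$, $K_2=K_1^3$ and $K=K_1+K_2$. Take a state of energy at most $E+1$ with $\langle T\rangle\asymp N$. Add $K$ distant slow particles and antisymmetrize. By symmetry and (F1), the first $N$ particles satisfy
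$$\langle\mathbb H-E\rangle\le C(K/N)\langle T\rangle. \tag{22}$$

Condition on the momenta and spins of the last $K_1$ particles. Let $\Lambda$ be the largest modulus of these momenta, and let $Q=1(|p|\le\Lambda)$. Given the unordered set of all momenta, the expected number exceeding $\Lambda$ is at most $(N+K)/K_1$. Therefore
$$\mathbb E\langle B_Q\rangle\le CK_1^{-2/3}\langle T\rangle,\qquad N\,\mathbb E\Lambda\le K_1\langle T\rangle .$$
All three left-hand quantities are nonnegative. So some outcome satisfies these two bounds and (22), with larger constants and with its own $\langle T\rangle$.

For this outcome $\langle T\rangle\asymp N$, after a dilation if $m=0$. Then $\Lambda\le CK_1$, and (21) with $r=K_1^{-2}$ gives $\langle W_{<r}\rangle=o(N)$.

Next condition on the positions and spins of the other $K_2$ extra particles. Let $\mu'$ be their normalized empirical measure. Exchangeability gives
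$$\mathbb E\,D_{>r}(\mu_X-\mu')\le C/(rK_2)\to0.$$
This bounds the mean conditional variance of $\mu_X$ in the form $D_{>r}$. Hence
$$\mathbb E\big(\langle W\rangle-\tfrac N2D(n_\gamma)\big)_+=o(N).$$
Select an outcome as before, and if $m=0$ dilate so that $\tau(t\gamma)=J(\rho)$. Lemma 7(a) now applies. We obtain an antisymmetric $N$-body state $\Psi$ with $\langle\mathbb H-E\rangle\le CK$ and $\mathcal K\to0$.

**Step 2: weak measurement of the density.** Put
$$\ell=h^{5/9},\qquad \xi_*=h^{-4/7},\qquad \Delta_*=h^{-5/2}\xi_*^{3/2}.$$
Choose a cutoff $\zeta_1$ equal to $1$ near $\operatorname{supp}\zeta$. Let the functions $u_\alpha$ be:

* the $y_i$, with weights $c_\alpha=1$;
* $\zeta_1\cos(\xi\cdot x)$ and $\zeta_1\sin(\xi\cdot x)$, with weights $c_\alpha=(1+\xi^2)^{-1}$, where $\xi$ runs over the dual lattice of a large fixed cube and $|\xi|\le\xi_*$.

Set $O_\alpha=\sum_iu_\alpha(x_i)$ and
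$$F_\omega(X)=\prod_\alpha(2\pi\Delta_*)^{-1/4}e^{-(O_\alpha-\omega_\alpha)^2/4\Delta_*}.$$
Consider the normalized states $F_\omega\Psi$, with probability $\|F_\omega\Psi\|^2d\omega$. The mean variance of each $O_\alpha$ is at most $\Delta_*$, and mean potential energies are unchanged.

The off-diagonal kernel of $t$ is bounded by $Ch|x-x'|^{-4}$, and
$$0\le1-\int F_\omega(X)F_\omega(X')\,d\omega\le\sum_\alpha\frac{|O_\alpha(X)-O_\alpha(X')|^2}{8\Delta_*}.$$
By Schur's test, the mean kinetic energy increases by at most
$$\frac{CNh}{\Delta_*}\sum_\alpha\|u_\alpha\|_\infty\|\nabla u_\alpha\|_\infty\le \frac{C\xi_*^4}{h^2\Delta_*}=Ch^{-13/14}.$$
Likewise $h^3\sum_\alpha c_\alpha\Delta_*\le Ch^{-13/14}$.

By Markov's inequality, some outcome has $\mathcal K\to0$ and $\langle\mathbb H-E+\mathbb A\rangle=o(h^{-1})$, where
$$\mathbb A=h^3\sum_\alpha c_\alpha(O_\alpha-\bar O_\alpha)^2$$
and $\bar O_\alpha$ are the expectations in that outcome. Centre this state by Lemma 7(b), transforming the $u_\alpha$ and $\zeta_1$ along with it.

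**Step 3: removing large excitations.** We localize in $\mathcal N=d\Gamma(\Pi^\perp)$, as in Lieb–Solovej and Lewin–Nam–Serfaty–Solovej.

We have $\langle\mathcal N\rangle\le CN\mathcal K$. Choose $\delta\to0$ with $\delta\ge h$ and $\mathcal K/\delta\to0$. The nonnegative form $\mathbb H-E+\mathbb A$ changes $\mathcal N$ by at most $2$. It is bounded above by $d\Gamma(H)+CN/h$, which commutes with $\mathcal N$. A smooth quadratic partition of unity in $\mathcal N/\delta N$ therefore has localization error at most
$$C(\delta N)^{-2}N/h\le C.$$

The part supported in $\{\mathcal N\le\delta N\}$ has norm tending to $1$. Call its normalization $\Psi$. It still satisfies $\mathcal K\to0$ and $\langle\mathbb H-E+\mathbb A\rangle=o(h^{-1})$. It is centred, because $|\int y_i^h\sigma|^2\le Ch^3\langle\mathbb A\rangle=o(h^2)$. In addition,
$$h^3\langle B_\Pi\rangle\le C\delta^{2/3}\mathcal K=o(S^2). \tag{23}$$

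We prove (19) for this state. Fix $\varepsilon>0$.

**Step 4: the ranges $r<\varepsilon h$ and $r>\ell$.** By (21) and (23),
$$h^3\langle W_{<\varepsilon h}\rangle\le C\varepsilon^2h^2+o(S^2).$$
For the long range,
$$2h^3\langle W_{>\ell}\rangle\le D_{>\ell}(n_\gamma)+2\langle D_{>\ell}(\zeta_1(\mu_X-n_\gamma))\rangle+2\langle D_{>\ell}((1-\zeta_1)\mu_X)\rangle .$$

The kernel has Fourier transform $4\pi\xi^{-2}e^{-\ell^2\xi^2/4}$. Cut it off smoothly beyond the diameter of $\operatorname{supp}\zeta_1$, and expand it in a Fourier series on the cube. The coefficients are $O((1+\xi^2)^{-1})$. Those with $|\xi|>\xi_*$ sum to $O(h^\infty)$, since $\ell\xi_*=h^{-1/63}$. So the second term is at most $Ch^3\langle\mathbb A\rangle+O(h^\infty)=o(h^2)$.

In the third term the self-interaction is $O(h^3/\ell)=o(h^2)$. For the rest, use $1-\zeta_1\le(1-\zeta)^2$ and split as in (21), with $Q=\Pi$. By Lemma 2(b) and (17), terms containing a factor $\Pi$ are at most
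$$C\ell^{-1}\tau(\Pi(1-\zeta)^2)\,S^2\le Ch^2\ell^{-1}S^2.$$
The remaining term is $o(S^2)$ by (20) and (23).

**Step 5: the range $\varepsilon h\le r\le\ell$.** The algebra here follows Bach and Graf–Solovej. Fix $f=f_{z,r}$ and put $M=C_\varepsilon(r/h)^3\ge1+\operatorname{Tr}f\Pi$. Then
$$\Big\langle\sum_{i\ne j}f_if_j\Big\rangle-(\operatorname{Tr}f\gamma)^2\le\|(d\Gamma(f)-\operatorname{Tr}fP)\Psi\|^2-\operatorname{Tr}f^2\gamma. \tag{24}$$
Decompose
$$d\Gamma(f)-\operatorname{Tr}fP=A_+-A_-+b+b^*,$$
$$A_+=d\Gamma(P^\perp fP^\perp),\qquad A_-=\operatorname{Tr}fP-d\Gamma(PfP),\qquad b=d\Gamma(PfP^\perp).$$
We use four facts.

* $0\le A_-\le M$.
* $b^*b\le MA_+$, by Cauchy–Schwarz.
* $[b,b^*]\le d\Gamma(PfP^\perp fP)\le\operatorname{Tr}PfP^\perp f$.
* $P^\perp fP^\perp\le2(\Pi-P)f(\Pi-P)+2\tilde f$, where $\tilde f=\Pi^\perp f\Pi^\perp$. The first summand has trace at most $2M$.

Together with the Pauli principle, they give, for $0<\varepsilon'<1$,
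$$\|(d\Gamma(f)-\operatorname{Tr}fP)\Psi\|^2\le(1+\varepsilon')\operatorname{Tr}PfP^\perp f+\frac C{\varepsilon'}\mathcal R_f,$$
$$\mathcal R_f=M\operatorname{Tr}(fY+\tilde f\gamma)+\Big\langle\sum_{i\ne j}\tilde f_i\tilde f_j\Big\rangle .$$
Integrate over the present range. By (17), (20) and (23),
$$h^6\int\mathcal R_f\,d\nu\le C_\varepsilon\ell^2\tau Y+o(S^2)\le C_\varepsilon h^{1/9}S^2+o(S^2).$$

Next, $\operatorname{Tr}PfP^\perp f=\operatorname{Tr}f^2P-\operatorname{Tr}PfPf$. Since $\tau P\to1=\tau\gamma$,
$$h^6\int\operatorname{Tr}f^2P\,d\nu\le Ch^2/\varepsilon,\qquad h^6\int\operatorname{Tr}f^2(P-\gamma)\,d\nu=o(h^2).$$
Finally, $h^6\int\operatorname{Tr}PfPf\,d\nu$ differs from $h^6\operatorname{Ex}(P)$ by $O(\varepsilon^2h^2+h^3/\ell)$.

Insert these bounds in (24), take $\varepsilon'=\varepsilon^3$, and add Step 4. This gives (19) up to an error $C\varepsilon^2h^2$. Since $\varepsilon$ is arbitrary, (19) follows. ∎

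## 7. Proofs of the theorems

In each theory, the energy divided by $N$ has the form $\tau(t\gamma)-g\mathcal W$. For HFB,
$$2\mathcal W=D(n_\gamma)-h^6\operatorname{Ex}(\gamma)+h^6\operatorname{Ex}(\alpha).$$
Slater determinants are admissible in all three theories. So we need an upper bound for HF and lower bounds for Q and HFB.

**Upper bound.** Let $\gamma$ be the projection onto the $N$ lowest eigenfunctions of $H$. By (12), it differs from $P$ by $o(h^{-2})$ eigenfunctions, all with eigenvalues in $[-h,h]$. Hence $\mathcal K=o(h^2)$, and the proof of (13) applies to $\gamma$. By (16),
$$\tau(t\gamma)-g\mathcal W\le e_0+h^2e_1+o(h^2). \tag{25}$$

**Lower bounds.** For any centred sequence satisfying (19), Proposition 6 and (13) give
$$\tau(t\gamma)-g\mathcal W\ge e_0+h^2e_1+c\mathcal K-o(h^2). \tag{26}$$
For Q, Proposition 8 supplies such a sequence of almost ground states.

For HFB, take minimizers if $m>0$. If $m=0$, take states with $\tau(t\gamma)=J(\rho)$ whose normalized energy at coupling $N^{2/3}\kappa_N^{\rm HFB}$ is $o(h^2)$. By (F1) the kinetic energy is bounded, and Kato's inequality gives $h^6\operatorname{Ex}(\alpha)=O(h^2)$. Lemma 7 therefore lets us assume that $\gamma$ is centred.

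Since $\alpha\alpha^*\le\gamma(1-\gamma)$, Kato's inequality and (17) give
$$h^6\operatorname{Ex}(\alpha)+h^6\operatorname{Ex}(\gamma-P)\le Ch^2\tau(tY)\le ChS^2. \tag{27}$$
This implies (19), and hence (26).

**Proof of Theorem 2.** Combine (25) and (26). ∎

**Proof of Theorem 1.** Take $m=0$ and $g=g_c$. Then $e_0=0$, and
$$J(\rho)=\frac q{8\pi^2}\int k^4=\frac{g_c}2D(\rho),\qquad e_1=\frac{g_c}\pi\Big(1+\frac{2q}{27}\Big)J(\rho).$$
Put $g_N=N^{2/3}\kappa_N^\#$. The trial state satisfies $g_N\mathcal W\le\tau(t\gamma)$. The states in (26) satisfy $\tau(t\gamma)=g_N\mathcal W+o(h^2)$. For all of them $\mathcal W\to J(\rho)/g_c$, by (16) and Proposition 6. So (25) and (26) yield
$$N^{2/3}\kappa_N^\#=g_c\Big(1+\frac{g_c}\pi\Big(1+\frac{2q}{27}\Big)N^{-2/3}+o(N^{-2/3})\Big).$$
Inverting this relation gives the theorem. ∎

**Proof of Theorem 3.** For HFB minimizers, (25) and (26) give $\mathcal K=o(h^2)$. By (12), for every $\varepsilon>0$,
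$$\tau Y\le\tau\Pi_{\varepsilon h}+\frac{\mathcal K}{\varepsilon h}\le C\varepsilon h+o(h).$$
Thus $\tau((1+t)Y)=o(h)$, and $\operatorname{Tr}\alpha\alpha^*\le\operatorname{Tr}Y=o(N^{2/3})$. By (27), the pairing energy $\frac g2h^3\operatorname{Ex}(\alpha)$ tends to zero.

It remains to compare with HF. Lay half-open intervals, whose lengths are the eigenvalues of $\gamma$, consecutively in $[0,N)$. Select those that meet $\vartheta+\mathbb Z$, where $\vartheta$ is uniform in $[0,1)$. The corresponding eigenvectors define a random projection $\Gamma$ of rank $N$, with
$$\mathbb E\,\Gamma=\gamma,\qquad\mathbb E(\Gamma-\gamma)^2=\gamma(1-\gamma).$$
By convexity, $\mathbb E D(n_\Gamma)\ge D(n_\gamma)$. Kato's inequality then gives
$$0\le E^{\rm HF}-E^{\rm HFB}\le\tfrac g2h^3\big(\operatorname{Ex}(\alpha)+\mathbb E\operatorname{Ex}(\Gamma-\gamma)\big)\le Ch^{-1}\tau(tY)\to0.\qquad∎$$
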